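# On Gröbner Bases in Group Rings of Graphs of Groups

Claude

*Autonomous unpublished manuscript*

**Summary.** Finitely generated right ideals are known to have finite, computable Gröbner bases in the group rings of virtually free groups and of polycyclic groups. We prove a combination theorem for graphs of groups which contains both cases. It yields such bases for surface groups, graph manifold groups and right-angled Artin groups with chordal defining graph. We also show that a single further HNN extension along cyclic subgroups can destroy the property. The free-by-cyclic one-relator group $\langle a,t\mid [[[a,t],t],t]\rangle$ has a finitely generated subgroup with undecidable membership problem.

## 1 Introduction

Buchberger's method [Bu65] turns generators of a polynomial ideal into rewriting rules and completes them until reduction decides membership. In a group ring $K[G]$ one can proceed in the same way once $G$ is well-ordered. Let ${\sf HT}(f)$ be the largest element in the support of $f$. A finite subset $B$ of a right ideal $I$ is a *strong Gröbner basis* if for each $0\ne f\in I$ there are $b\in B$ and $g\in G$ with ${\sf HT}(bg)={\sf HT}(f)$. Since well-orderings of nontrivial groups are never compatible with multiplication, Buchberger's finiteness argument does not apply.

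Such bases solve at least the subgroup problem. For $U\subseteq G$ we have, by [Re95, Section 5.1],
$$g\in\langle U\rangle\iff g-1\in\sum_{u\in U}(u-1)K[G].\tag{1}$$

Reinert [Re95] constructed finite Gröbner bases for finitely generated right ideals over finite, free, plain, context-free and nilpotent groups. For free groups see also Rosenmann [Ro93]. Lo [Lo98] and Madlener and Reinert [MaRe98] added the polycyclic groups. The resulting list is tabulated in [Re03], and we know of no later extension of it. For surface groups and hyperbolic groups, Avramidi [Av21] and Avramidi and Delzant [AvDe23] have division algorithms for ideals with few generators.

For graphs of groups, Kapovich, Weidmann and Myasnikov [KaWeMy05] solve the subgroup problem by folding, and Åberg [Åb82] proves coherence of amalgams over Noetherian rings. Neither result gives Gröbner bases. On the negative side, Kazachkov [Ka26] recently proved that a right-angled Artin group has solvable subgroup problem only if its graph is chordal. For one-relator groups the submonoid problem is undecidable [Gr20], while the subgroup problem is recorded as open in [GrLe26].

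We pursue three tasks:

- Solve linear equations over the group ring of a graph of groups.
- Find an ordering of the group for which finite Gröbner bases exist and can be computed.
- Decide whether the construction can be iterated.

The paper is organized as follows. Section 2 defines Gröbner bases over ordered $G$-sets, and with them *Gröbner pairs* $(G,C)$ and *Gröbner groups*. In a Gröbner group there is one decidable well-ordering for which a finite strong Gröbner basis of every finitely generated right ideal can be computed. Section 3 decomposes modules along the Bass–Serre tree. Section 4 contains the main new argument, and Section 5 derives finite bases from it. Section 6 treats special classes of groups and Section 7 the undecidability results.

The main results are the following.

**Theorem A.** *Let $G$ be the fundamental group of a finite graph of groups with at least one edge, in which each vertex group forms a Gröbner pair with each incident edge group. Then membership in finitely generated submodules of $K[G]^n$ is decidable, and syzygies can be computed. Suppose moreover that the edge groups are abelian and that:*

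- *(T1) the edge groups are undistorted in $G$;*
- *(T2) there is a $k$ such that for each geodesic $w_0,\dots,w_l$ of the Bass–Serre tree the descending chain of groups $G_{w_0}\cap\dots\cap G_{w_i}$ has at most $k$ strict inclusions.*

*If some vertex group is a Gröbner group, then so is $G$.*

**Theorem B.** *The class of Gröbner groups is closed under free products and finite extensions. It contains:*

1. *the virtually polycyclic and the virtually free groups;*
2. *the torsion-free hyperbolic groups that are fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups, and hence all surface groups and all finitely generated Fuchsian groups;*
3. *the fundamental groups of graph manifolds.*

*A right-angled Artin group is a Gröbner group if and only if its graph is chordal.*

Put $[x,y]=x^{-1}y^{-1}xy$. The hydra groups [DiRi13] are
$$\Gamma_k=\langle a_1,\dots,a_k,t\mid t^{-1}a_1t=a_1,\ t^{-1}a_it=a_ia_{i-1}\ (i>1)\rangle .$$
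They are free-by-cyclic. Eliminating $a_{i-1}=[a_i,t]$ shows that they are one-relator groups.

**Theorem C.** *The group $\Gamma_3=\langle a,t\mid[[[a,t],t],t]\rangle$ has a finitely generated subgroup with undecidable membership problem. The associated right ideal has no finite strong Gröbner basis for any decidable well-ordering. The group $\Gamma_k$ is a Gröbner group if and only if $k\le2$.*

As in the definition of strong reduction in [Re95, Section 4.2], we allow any well-ordering. We do not require it to come from a finite convergent presentation.

## 2 Basic Definitions

Throughout, $K$ is a field with effective arithmetic, groups are finitely generated with solvable word problem, and modules are right modules. Algorithms concern a fixed group and may use finitely many constants attached to it. An object that is known to exist and can be recognized is found by enumeration.

For $X\subseteq G$ let $K[X]^n$ be the space of vectors in $K[G]^n$ supported in $X$. We call $K[G]$ **computable** if, for any finite list of vectors, we can decide membership in the submodule they generate and compute finitely many generators of their syzygies. We can then compute the kernel of any homomorphism from $K[G]^n$ to a finitely presented module. Group rings of virtually polycyclic groups are right Noetherian [Ha54].

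**Definition 2.1.** Let $\Omega$ be a nonempty well-ordered left $G$-set. For $\omega\in\Omega$ let $G_\omega$ be its stabilizer and put
$$P_\omega=\{h\in G\mid h\omega<\omega\}.$$
A vector $f$ is **$\omega$-bounded** if it is supported in $P_\omega\cup G_\omega$. Its **head** ${\sf hd}_\omega f$ is then its part supported in $G_\omega$.

For a submodule $M\subseteq K[G]^n$, the heads of its $\omega$-bounded elements form a $K[G_\omega]$-module ${\sf hd}_\omega M$, because $P_\omega G_\omega=P_\omega$. A finite set $B\subseteq M$ is a **Gröbner basis over $\Omega$** if, for every $\omega$, the heads of the $\omega$-bounded elements of $B$ generate ${\sf hd}_\omega M$.

For $\Omega=G$ and $n=1$, we have ${\sf HT}(f)=g$ exactly when $fg^{-1}$ is $g$-bounded with nonzero head. So a Gröbner basis over $G$ is a strong Gröbner basis. If the ordering is decidable, reduction by it is effective: to reduce a term $g$ by $b$, try the multiples $bh^{-1}g$ with $h\in\operatorname{supp}b$. Thus a finite strong Gröbner basis decides membership.

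**Lemma 2.2.** *If $M'\subseteq M$ and ${\sf hd}_\omega M'={\sf hd}_\omega M$ for all $\omega$, then $M'=M$. In particular a Gröbner basis generates $M$.*

**Proof:** Fix $\omega_0\in\Omega$. For $0\neq f\in M$ let $\theta=g\omega_0$ be the largest point $h\omega_0$ with $h\in\operatorname{supp}f$. Then $fg^{-1}$ is $\theta$-bounded. Choose a $\theta$-bounded $f'\in M'$ with the same head. The vector $f-f'g$ is zero or has a smaller $\theta$, so induction applies. q.e.d.

**Definition 2.3.** Let $C\le G$ be virtually polycyclic with $K[C]$ computable. We call $(G,C)$ a **Gröbner pair** if $G/C$ has a decidable well-ordering for which the following is possible. Given a finitely presented $K[G]$-module $N$ and a homomorphism $\xi:K[G]^n\to N$, compute a Gröbner basis of $\ker\xi$ over $G/C$. We call $G$ a **Gröbner group** if $(G,1)$ is a Gröbner pair.

Every finitely generated submodule is such a kernel. The pair $(C,C)$ is a Gröbner pair whenever $K[C]$ is computable.

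**Lemma 2.4 (Elimination).** *Let $(G,C)$ be a Gröbner pair and $M=\ker\xi$. Then generators of the $K[C]$-module $M\cap K[C]^n$ can be computed, and $K[G]$ is computable.*

**Proof:** By Lemma 2.2 we can compute generators of $M$, and in particular syzygies. Let $\omega=aC$ be the least point of $G/C$. Then $P_\omega=\emptyset$, so
$${\sf hd}_\omega(aM)=a\,(M\cap K[C]^n)\,a^{-1}.$$
A Gröbner basis of the submodule $aM$ gives generators of the left side. Finally, $y\in N$ is zero if and only if $1$ lies in its annihilator in $K[C]$, which we can now decide. q.e.d.

**Remark 2.5 (Lifting).** Let $\Omega\to\Omega'$ be an equivariant map of well-ordered $G$-sets, where $\Omega$ is ordered first by images and then within fibres. If $\omega\mapsto\omega'$, then $P_\omega=P_{\omega'}\cup\{a\in G_{\omega'}\mid a\omega<\omega\}$. Hence
$${\sf hd}_\omega M={\sf hd}_\omega({\sf hd}_{\omega'}M),$$
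where the outer head is taken in the fibre, a $G_{\omega'}$-set.

Let $b_i\in M$ be $\omega'$-bounded and $r_i\in K[G_{\omega'}]$. We call $\sum b_ir_i$ a **lift** of $\sum({\sf hd}_{\omega'}b_i)r_i$. If the latter is $\omega$-bounded, so is the lift, with the same $\omega$-head.

**Lemma 2.6.** *If $H\le G$ has finite index and $(H,C)$ is a Gröbner pair, then so is $(G,C)$.*

**Proof:** Order the finite set $G/H$ arbitrarily, and order each fibre of $G/C\to G/H$ as a translate of $H/C$. Let $\omega'\in G/H$. Over the computable ring $K[G_{\omega'}]$, the module $K[P_{\omega'}\cup G_{\omega'}]^n$ is free of finite rank and $N$ is finitely presented. So we can compute the $\omega'$-bounded part of $M$, and with it ${\sf hd}_{\omega'}M$. Lift a Gröbner basis of this module over the fibre, and take the union over all $\omega'$. q.e.d.

**Lemma 2.7.** *Let $(G,C)$ be a Gröbner pair, let $\sigma_1,\dots,\sigma_m\in K[G]^n$, and let $H$ be the subgroup generated by their supports. Then we can compute a Gröbner basis of $M=\sum\sigma_iK[G]$ over $G/C$ that lies in $\sum\sigma_iK[H]$.*

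**Proof:** Membership in $H$ is decidable by (1) and Lemma 2.4. Let $B$ be any Gröbner basis. For $b\in B$ and $g\in\operatorname{supp}b$, let $b_g$ be the part of $b$ supported in $Hg$. Then $b_gg^{-1}\in\sum\sigma_iK[H]$.

If $b$ is $\omega$-bounded, so are its parts, and ${\sf hd}_\omega b$ is the sum of their heads. For a part with nonzero head we may take $g\in G_\omega$. Then $b_gg^{-1}$ is $\omega$-bounded with head $({\sf hd}_\omega b_g)g^{-1}$. So the vectors $b_gg^{-1}$ form a Gröbner basis. q.e.d.

## 3 The Concept of Folding

In Sections 3 to 5, $G$ satisfies the hypothesis in the first sentence of Theorem A. It acts from the left on its Bass–Serre tree $T$. Normal forms make this action and the geodesics of $T$ computable.

An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. Let $T_e$ be the component of $T\setminus e$ containing $t(e)$, and let ${\rm Lk}(w)$ be the set of edges with origin $w$. Fix a base vertex $v_0$.

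The next lemma is an effective form of known ideas: the Mayer–Vietoris presentations of Waldhausen [Wa78], and termination by a chain condition as in [Åb82, KaWeMy05].

**Lemma 3.1.** *Given a finitely presented module $N$ and $\xi:K[G]^n\to N$, we can compute subspaces $N_c\subseteq N$, indexed by the vertices and edges $c$ of $T$, such that:*

1. *$N_{gc}=N_cg^{-1}$, and $N_c$ is a $K[G_c]$-module with a known finite presentation;*
2. *$N_e=N_{\bar e}\subseteq N_{o(e)}$ and $\xi(K[G_{v_0}]^n)\subseteq N_{v_0}$;*
3. *$N(e)\cap N(\bar e)=N_e$, where $N(e)=\sum_{v\in T_e}N_v$.*

*In particular equality in $N$ is decidable.*

**Proof:** Present $N$ as a quotient of $K[G]^m$. List the relators, together with representatives of the images under $\xi$ of the unit vectors. Let $Y$ be a finite subtree containing $v_0$ and all $hv_0$ with $h$ in the support of a listed vector. Put
$$F_c=K[\{g\mid gc\in Y\}]^m .$$
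This is a free $K[G_c]$-module of finite rank, and $F_{v_0}$ contains the listed vectors.

For fixed $g$, the cells $c$ with $gc\in Y$ form a tree. Hence $K[G]^m$ is the cokernel of the boundary map $\partial:\bigoplus F_e\to\bigoplus F_v$, where the first sum runs over unoriented edges. Factor the relators out of $F_{v_0}$, and their translates out of the translates of $F_{v_0}$. We obtain finitely presented modules $N_c$ with $N=\operatorname{coker}\partial$.

By Lemma 2.4 we can compute the kernel $Z$ of each map $N_e\to N_{o(e)}$. If $Z\ne0$, replace $N_e$ by $N_e/Z$, and factor the submodule generated by the image of $Z$ out of $N_{t(e)}$. Do this equivariantly. The cokernel of $\partial$ does not change. There are finitely many orbits of edges and each $N_e$ is Noetherian, so the process stops with all these maps injective.

The edges supporting a nonzero chain $z$ form a finite forest, and $\partial z$ is nonzero at each of its leaves. Thus $\partial z$ is never supported at a single vertex, and each $N_v$ embeds in $N$.

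Now let $y\in N(e)\cap N(\bar e)$, and represent it by chains $y_1$ on $T_e$ and $y_2$ on $T_{\bar e}$. Then $y_1-y_2=\partial z$ for some $z$. Restricting to $T_e$ gives $y_1=\partial(z|_{T_e})\pm z_e$, so $y\in N_e$. This proves 3.

To test whether an element of $N$ is zero, add it to the list and test it in $N_{v_0}$. q.e.d.

## 4 The Concept of Jumps

We keep this notation, put $M=\ker\xi$, and call $\xi(f)$ the **value** of $f$.

We first order the tree. A link ${\rm Lk}(w)$ is a finite union of coset spaces $G_w/G_e$. Order these as in Definition 2.3 and place them one after another. A Gröbner basis over the link is then obtained as the union of bases over its orbits.

Fix such an ordering on ${\rm Lk}(v_0)$. For each $\varepsilon$ in a set of orbit representatives of oriented edges, also fix such an ordering of ${\rm Lk}(o(\varepsilon))$, called its *model ordering*. For $w\ne v_0$ let $p_w$ be the edge from $w$ towards $v_0$. Compute $\gamma_w$ and $\varepsilon$ with $p_w=\gamma_w\varepsilon$, and transport the model ordering to ${\rm Lk}(w)$ by $\gamma_w$.

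Vertices are compared by their distance $|w|$ from $v_0$, and then by the first edges in which their geodesics from $v_0$ differ. Oriented edges are compared by their origins, and then within the link. Both are decidable well-orderings, independent of $N$. Call an edge **outward** if it points away from $v_0$. Outward edges compare as their termini do.

**Definition 4.1.** For oriented edges $d,\theta$ define the $K[G_d]$-modules
$$D(d,\theta)=N_d\cap\xi\big(K[\{h\mid hd<\theta\}]^n\big),\qquad D^+(d,\theta)=N_d\cap\xi\big(K[\{h\mid hd\le\theta\}]^n\big).$$
The edge $\theta$ **jumps** if $D(\theta,\theta)\ne D^+(\theta,\theta)$.

**Lemma 4.2.** *Only finitely many edges jump. If $\theta'$ is the largest jumping edge below $\theta$ in the orbit $Gd$, then $D(d,\theta)=D^+(d,\theta')$, which is a translate of $D^+(\theta',\theta')$. If there is no such edge, then $D(d,\theta)=0$.*

**Proof:** We have $D(d,\theta)=D(gd,\theta)g$, and likewise for $D^+$. So $\theta\in Gd$ jumps exactly when $D(d,\theta)\neq D^+(d,\theta)$. These modules form an ascending chain in the Noetherian module $N_d$, indexed by a well-ordered set. Hence each of the finitely many orbits contains only finitely many jumps.

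Since supports are finite, $D(d,\theta)$ is the sum of the $D^+(d,\theta')$ with $\theta'\in Gd$ and $\theta'<\theta$. The remaining claims follow by transfinite induction. q.e.d.

**Lemma 4.3.** *Let $e$ be an outward edge with terminus $w$, and let $X=\{h\mid hw=v_0\}$.*

1. *The module $W=N_w\cap\xi(K[P_w]^n)$ equals $\xi(K[X]^n)+\sum_{d\in{\rm Lk}(w)}D(\bar d,e)$.*
2. *Every $e$-bounded vector is $w$-bounded, with the same head. If $f$ is $w$-bounded with value in $N_w$, then ${\sf hd}_wf$ is a $K[G_w]$-combination of heads of $e$-bounded vectors with values in $N_e$.*
3. *If $e$ does not jump, then ${\sf hd}_wM=({\sf hd}_eM)K[G_w]$, and no edge of ${\rm Lk}(w)$ jumps.*

**Proof:** For $d\in{\rm Lk}(w)$ put $X_d=\{h\mid h^{-1}v_0\in T_d\}$. The sets $X$ and $X_d$ partition $G$. Vectors supported in $X$ have values in $N_w$, and vectors supported in $X_d$ have values in $N(d)$.

If $h\in X_d$, then $h\bar d$ is the outward edge ending at $hw$. Therefore
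$$hw<w\iff h\bar d<e,\qquad hw=w\iff h\bar d=e\qquad(h\in X_d).\tag{2}$$
The implication $h\bar d<e\Rightarrow hw<w$ holds for every $h\in G$. Indeed, if $h\bar d$ is not outward, then $|hw|<|o(h\bar d)|\le|o(e)|<|w|$. Since also $X\subseteq P_w$, this gives the inclusion $\supseteq$ in 1. Taking $d=\bar e$ gives $P_e\subseteq P_w$, and with it the first claim of 2.

Let $f$ be $w$-bounded with value in $N_w$, and split it as $f=f_X+\sum f_d$ along the partition. Then $\xi(f_d)\in N(d)$. Also
$$\xi(f_d)=\xi(f)-\xi(f_X)-\sum_{d'\ne d}\xi(f_{d'})\in N(\bar d).$$
So $\xi(f_d)\in N_d$ by Lemma 3.1. If $f$ is supported in $P_w$, then (2) gives $\xi(f_d)\in D(\bar d,e)$. This proves 1.

If ${\sf hd}_wf_d\ne0$, choose $a$ in its support. By (2), $a\bar d=e$ and $f_da^{-1}$ is $e$-bounded. Its value lies in $N_da^{-1}=N_e$, and ${\sf hd}_wf_d={\sf hd}_e(f_da^{-1})\,a$. This proves 2.

Suppose that $e$ does not jump. An $e$-bounded vector with value in $N_e$ then has the same value as a vector supported in $P_e$, so its head lies in ${\sf hd}_eM$. By 2, every $w$-bounded $f$ with value in $N_w$ satisfies
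$${\sf hd}_wf\in({\sf hd}_eM)K[G_w]\subseteq{\sf hd}_wM .$$
Taking $f\in M$ gives the equality in 3. For general $f$, subtracting an element of $M$ with the same head shows that $\xi(f)\in\xi(K[P_w]^n)$. For $d\in{\rm Lk}(w)$, all $d$-bounded vectors are $w$-bounded and $P_w\subseteq P_d$. Hence $d$ does not jump. q.e.d.

Let $E$ consist of $v_0$ and the termini of the outward jumping edges. This set is finite. By Lemma 4.3 it contains the origin of every jumping edge, so it is the vertex set of a subtree. For $w\notin E$ with incoming outward edge $e$, Lemma 4.3 and Remark 2.5 give
$${\sf hd}_wM={\sf hd}_e\big({\sf hd}_{o(e)}M\big)\,K[G_w].\tag{3}$$
Thus finitely many head modules determine all the others. It remains to compute them.

---

**Procedure: Head Modules**

**Given:** $N$, $\xi$ and the modules of Lemma 3.1.

**Find:** $E$, and for each $w\in E$ a finite set $B_w\subseteq M$ of $w$-bounded vectors whose heads generate ${\sf hd}_wM$.

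Start with the queue $\{v_0\}$. While it is nonempty, remove its least vertex $w$ and do the following.

1. Compute $W=N_w\cap\xi(K[P_w]^n)$. Compute $w$-bounded vectors $f_1,\dots,f_m$ with values in $N_w$ whose heads generate the heads of all such vectors.
2. Compute $B_w$.
3. Find the jumping edges $\theta\in{\rm Lk}(w)$ and the modules $D^+(\theta,\theta)$. Add the termini of the outward ones to the queue.

---

**Theorem 4.4.** *Each step is effective, and the procedure terminates with the stated output.*

**Proof:** By induction, the vertices of $E$ are treated in increasing order. So all jumping edges with origin below $w$ are known when $w$ is reached.

*Step 1.* For $w=v_0$ we have $W=0$, and we take the unit vectors. Otherwise let $e$ be the outward edge ending at $w$, and use the formula of Lemma 4.3 for $W$. The set $X$ is empty or a single coset of $G_w$, and one $d$ from each $G_w$-orbit suffices. Each $D(\bar d,e)$ is known by Lemma 4.2.

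For the $f_i$ take $e$-bounded preimages of generators of $D^+(e,e)$, together with $e$-bounded elements of $M$ whose heads generate ${\sf hd}_eM$. The latter are obtained from $B_{o(e)}$ by lifting. The heads of the $f_i$ generate the heads of all $e$-bounded vectors with values in $N_e$. By Lemma 4.3 they have the required property.

*Step 2.* Let $f$ be $w$-bounded with value in $N_w$. Subtracting a suitable $\sum f_ir_i$ leaves a vector supported in $P_w$, whose value lies in $W$. Hence
$${\sf hd}_wM=\Big\{\sum({\sf hd}_wf_i)r_i\ \Big|\ r_i\in K[G_w],\ \sum\xi(f_i)r_i\in W\Big\},$$
$$W^+:=N_w\cap\xi(K[P_w\cup G_w]^n)=W+\sum\xi(f_i)K[G_w].$$
The first module can be computed because $K[G_w]$ is computable. We find $B_w$ by enumeration. By lifting we can now also compute ${\sf hd}_\theta M$ for any $\theta\in{\rm Lk}(w)$.

*Step 3.* Treat each orbit $G_wd\subseteq{\rm Lk}(w)$ separately. Compute $Y=N_d\cap W^+$ by elimination in $N_w/W^+$. Find $w$-bounded vectors $g_j$ whose values generate $Y$ over $K[G_d]$. If all their heads vanish, no remaining edge of the orbit jumps, and we stop.

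Otherwise let $\theta=ad$ be the largest edge with $a$ in the support of one of these heads. Then $Y=D^+(d,\theta)$, and no remaining edge of the orbit above $\theta$ jumps. The vectors $g_ja^{-1}$ are $\theta$-bounded, and their values generate $D^+(\theta,\theta)$. For $r_j\in K[G_\theta]$ we have
$$\sum\xi(g_ja^{-1})r_j\in D(\theta,\theta)\iff\sum{\sf hd}_\theta(g_ja^{-1})\,r_j\in{\sf hd}_\theta M .$$
Since $K[G_\theta]$ is computable, we obtain $D(\theta,\theta)$ and can decide whether $\theta$ jumps.

Now replace $Y$ by $D(d,\theta)$, choose new vectors $g_j$ supported in $\{h\mid hd<\theta\}$, and repeat for the edges below $\theta$. The edges $\theta$ strictly decrease, so this loop ends.

The procedure terminates because $E$ is finite. q.e.d.

**Corollary 4.5.** *The ring $K[G]$ is computable.*

**Proof:** Let $M'$ be the submodule generated by the sets $B_w$. By (3) and induction on $|w|$, we have ${\sf hd}_wM'={\sf hd}_wM$ for all $w$. So $M'=M$ by Lemma 2.2. Membership is decidable by Lemma 3.1. q.e.d.

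## 5 Finite Gröbner Bases

Assume now that the edge groups are abelian and that (T1) and (T2) hold. We show that the recursion (3) needs only finitely many lifts.

**Lemma 5.1.** *Given $h\in G$ and an edge group $C$, we can compute a finite subset of $C$ containing all conjugates of $h$ that lie in $C$.*

**Proof:** Write $C$ as $\mathbb Z^r$ times a finite group, and let $\|c\|$ be the $\ell^1$-norm of the first component. By (T1) there is a $\lambda$ with $\|c\|\le\lambda|c|$, where $|\cdot|$ is word length in $G$. If $c=g^{-1}hg$, then $m\|c\|=\|c^m\|\le\lambda(m|h|+2|g|)$ for all $m\geq1$. Hence $\|c\|\le\lambda|h|$. q.e.d.

**Theorem 5.2.** *A Gröbner basis of $M$ over the vertex set of $T$ can be computed. Consequently $(G,G_v)$ is a Gröbner pair for each abelian vertex group $G_v$. If some vertex group is a Gröbner group, then so is $G$.*

**Proof:** We construct finite sets $B^0\subseteq B^1\subseteq\dots\subseteq M$. Let $B^0$ be the union of the sets $B_u$, $u\in E$. To obtain $B^{j+1}$, add to $B^j$ the following vectors.

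(a) For each $u\in E$, add the lifts of a Gröbner basis of ${\sf hd}_uM$ over ${\rm Lk}(u)$.

(b) Run through the finitely many choices of:

- distinct $b_1,\dots,b_m\in B^j$, and restrictions $\sigma_i$ of $b_i$ to subsets of their supports;
- a representative edge $\varepsilon$;
- an injection $\varphi$ from $Z=\bigcup\operatorname{supp}\sigma_i$ to $G_\varepsilon$ that sends each $h$ into the finite set given by Lemma 5.1.

For each choice apply Lemma 2.7 to the vectors $\varphi(\sigma_i)$, with the model ordering of ${\rm Lk}(o(\varepsilon))$. Write each resulting vector as $\sum\varphi(\sigma_i)r_i'$, where the $r_i'$ are linear combinations of words in $\varphi(Z)^{\pm1}$. Reading the same words in $Z^{\pm1}$ gives elements $r_i$. Add $\sum b_ir_i$. This vector lies in $M$ whether or not $\varphi$ comes from a conjugation.

For a vertex $w$ let $u$ be the last vertex of $E$ on the geodesic from $v_0$ to $w$. Let $S_w$ be the pointwise stabilizer of the geodesic from $u$ to $w$, and let $j(w)$ be the number of strict inclusions in (T2) along it. We prove by induction on $|w|$:

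$(*)$ There are $w$-bounded $b_1,\dots,b_m\in B^{j(w)}$ whose heads $\sigma_i$ generate ${\sf hd}_wM$ and are supported in $S_w$.

For $w\in E$ take $B_w$. Now let $e$ be an outward edge from $w$ to $w'\notin E$, and assume $(*)$ for $w$. We have $S_{w'}=S_w\cap G_e$.

Suppose first that $S_w\le G_e$. The $\sigma_i$ are supported in $G_e$, so the $G_e$-part of any element of $\sum\sigma_iK[G_w]$ lies in $\sum\sigma_iK[G_e]$. Hence ${\sf hd}_eM=\sum\sigma_iK[G_e]$. By (3) the same $b_i$ serve for $w'$.

Otherwise $j(w')=j(w)+1$. We claim that $B^{j(w)+1}$ contains lifts of a Gröbner basis of ${\sf hd}_wM$ over ${\rm Lk}(w)$ that is supported in $S_w$. For $w\in E$ this is (a).

For $w\notin E$ the group $S_w$ fixes $p_w=\gamma_w\varepsilon$. So $\varphi(h)=\gamma_w^{-1}h\gamma_w$, together with the $b_i$ and $\sigma_i$, is one of the choices in (b). Conjugation by $\gamma_w$ carries the basis computed there to a Gröbner basis over ${\rm Lk}(w)$ supported in $\langle Z\rangle\le S_w$. The vectors $\sum b_ir_i$ are its lifts. This proves the claim.

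The heads of the $e$-bounded lifts generate ${\sf hd}_eM$ and are supported in $S_w\cap G_e$. By (3) and Lemma 4.3 they give $(*)$ for $w'$.

By (T2), $j(w)\le k$ for all $w$, so $B^k$ is a Gröbner basis. Restricting to the orbit $G/G_v$ gives the second claim.

For the last claim, attach to the given vertex a new edge leading to a new vertex, both with trivial group. This does not change $G$, and the hypotheses persist with $k+1$ in place of $k$. Apply the second claim to the new vertex. q.e.d.

Corollary 4.5 and Theorem 5.2 prove Theorem A.

## 6 Special Classes of Groups

We first provide Gröbner pairs to which Theorem A can be applied.

**Lemma 6.1.** *If $A$ is virtually polycyclic and $C$ is normal in $A$, then $(A,C)$ is a Gröbner pair.*

**Proof:** We use induction on the Hirsch length of $A$. The pair $(1,1)$ is handled by linear algebra, so finite groups are Gröbner groups by Lemma 2.6.

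Suppose that $A/C$ is infinite. By Lemma 2.6 we may assume $A=H\rtimes\langle t\rangle$ with $C\le H$ and $t$ of infinite order. By induction $(H,H)$ and $(H,C)$ are Gröbner pairs. So Theorem 4.4 applies to the action of $A$ on the line with vertex set $A/H$.

All stabilizers equal $H$. By (3), for every vertex $w$ one of the finitely many sets $B_u$ consists of $w$-bounded vectors whose heads generate ${\sf hd}_wM$.

Order $A/C$ first by the image in $A/H$. Order the fibre over $t^iH$ through the $H$-equivariant bijection $hC\mapsto ht^iC$ with $H/C$. Lifting Gröbner bases over $H/C$ of the finitely many modules ${\sf hd}_uM$ gives a Gröbner basis over $A/C$.

If $A/C$ is finite, the cases already treated show that $C$ is a Gröbner group. So $(C,C)$ is a Gröbner pair, and Lemma 2.6 applies. q.e.d.

**Lemma 6.2.** *Let $F$ be a finitely generated free group and $C\le F$ cyclic or trivial. Then $(F\times\mathbb Z^r,C\times\mathbb Z^r)$ is a Gröbner pair, and $F\times\mathbb Z^r$ is a Gröbner group.*

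**Proof:** By M. Hall's theorem [LySc77, I.3.10], $F$ has a subgroup $F_0=C*F'$ of finite index. If $F'=1$, use Lemmas 6.1 and 2.6. Otherwise $F_0\times\mathbb Z^r$ is the fundamental group of a graph of groups with one vertex group $C\times\mathbb Z^r$, all of whose edge groups equal the direct factor $\mathbb Z^r$. Conditions (T1) and (T2) are clear. Apply Lemma 6.1, Theorem 5.2 and Lemma 2.6. q.e.d.

**Proof of Theorem B:** Closure under free products is Theorem A with a trivial edge group. Closure under finite extensions is Lemma 2.6. Item 1 follows from Lemmas 6.1 and 6.2.

*Item 2.* Lemma 6.2 supplies the pairs. Cyclic subgroups of hyperbolic groups are undistorted, which is (T1).

In a torsion-free hyperbolic group each nontrivial element lies in a unique maximal cyclic subgroup. Let $m(e)$ be the index of a nontrivial edge group $G_e$ in its maximal cyclic subgroup. This number depends only on the orbit of $e$. If a path of positive length has nontrivial stabilizer, then all its edge groups lie in one maximal cyclic subgroup. The stabilizer has index $\operatorname{lcm}m(e)$ there. Only finitely many indices occur, which gives (T2).

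Closed orientable surface groups of genus at least two split in this way along a simple closed curve. The other surface groups and the finitely generated Fuchsian groups are finite extensions of these, or fall under item 1.

*Item 3.* Sol manifolds fall under item 1. Any other graph manifold with nontrivial JSJ decomposition has a finite cover whose pieces are products $\Sigma\times S^1$, where $\Sigma$ is an orientable surface with boundary and $\chi(\Sigma)<0$. The fibres of adjacent pieces are independent in the common torus, and the subgroups of these tori are undistorted; see [KaLe98].

Lemma 6.2 supplies the pairs. The stabilizer of a geodesic with two edges is the fibre subgroup of its middle vertex. So geodesics with three edges have trivial stabilizer, and (T2) holds.

*Right-angled Artin groups.* If the graph is chordal, the group is the fundamental group of a tree of free abelian groups, whose vertex and edge groups are generated by cliques (cf. [Dr87]). Lemma 6.1 supplies the pairs. Clique subgroups are retracts, which gives (T1).

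Each vertex stabilizer embeds in the abelianization, and each vertex or edge stabilizer maps onto a coordinate subgroup. By induction on its length, the stabilizer of a path therefore also maps isomorphically onto a coordinate subgroup. This gives (T2).

If the graph is not chordal, it has an induced cycle of length at least four. The group then has a finitely generated subgroup with undecidable membership problem, by Mihailova [Mi58] for length four and by Kazachkov [Ka26, Theorem 1.1] for greater lengths. By (1) it is not a Gröbner group. q.e.d.

Corollary 4.5 does not need (T1) or (T2). So $K[G]$ is computable for every finite graph of finitely generated abelian groups, including all Baumslag–Solitar groups. It is also computable for every finite graph of finitely generated free groups with cyclic edge groups.

## 7 Undecidability Results

One would like to iterate Theorem A and obtain every group built by repeated amalgams and HNN extensions along cyclic subgroups. We show that this is impossible.

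The simulation of counter machines by arithmetic progressions goes back to Conway [Co72]. Kazachkov [Ka26] realizes it by double cosets, and passes to subgroups by adjoining a letter that centralizes a free group of rank two. We use both ideas. The additional point is that a cyclic group suffices, which leads to a one-relator group.

In this section permutations act on the right. Let $Q$ be a finite set and $V=Q\times\mathbb Z$. A *class* is a set $\{i\}\times(r+m\mathbb Z)$ with $m>0$. Call a permutation of $V$ **piecewise affine** if $V$ is partitioned into finitely many classes, each of which is mapped onto a class by a rule $(i,r+mn)\mapsto(i',r'+m'n)$ with $m'>0$. Refining partitions shows that such permutations are closed under composition.

**Lemma 7.1.** *There are $Q$, a piecewise affine permutation $\pi$ of $V$, and a point $x\in V$ whose $\langle\pi\rangle$-orbit is not recursive.*

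**Proof:** By Minsky [Mi67] there is a two-counter machine for which the set of configurations leading to a halt is not recursive. Let $Q$ be its set of states, with halting state $0$. Every other state $i$ carries one of two instructions:

- increase a counter and go to $j$;
- if a counter is positive, decrease it and go to $j$, and otherwise go to $j'$.

After inserting idle steps we may assume $j,j'\ne i$. Attach the primes $2$ and $3$ to the counters, and let $p$ be the prime used in state $i$. For the first instruction put $F(i,n)=(j,5pn)$. For the second put $F(i,n)=(j,5n/p)$ if $p\mid n$, and $F(i,n)=(j',5n)$ otherwise.

Thus $F$ consists of finitely many *branches*, each mapping a class affinely onto a disjoint class. Let $V_n$ be the set of points that reach $(0,n)$ under iteration of $F$, and let $O=\bigcup_{n\in\mathbb Z}V_n$. The machine halts from state $i$ with counters $\alpha,\beta$ exactly when $(i,2^\alpha3^\beta)\in O$. So $O$ is not recursive.

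With the edges $\{y,F(y)\}$, each $V_n$ is a tree, and this tree is finite. For $n\ne0$ this holds because points have finitely many preimages and $F$ raises the $5$-adic valuation by one. For $n=0$ we have $V_0\subseteq Q\times\{0\}$.

For each branch take the involution that exchanges $y$ and $F(y)$ for all $y$ in its domain and fixes the other points. Let $\rho$ be the product of these involutions, in any order. On $V_n$ it is a product of transpositions, one for each edge of the tree. Each successive transposition merges two cycles, so $\rho$ is a single cycle on $V_n$. This is Dénes's observation [De59].

Let $\tau$ send $(0,n)$ to $(0,n+1)$ for all $n$ and fix the other points, and put $\pi=\rho\tau$. Starting at $(0,n)$, the permutation $\pi$ runs through $V_n$ and then arrives at $(0,n+1)$. So the orbit of $x=(0,0)$ is $O$. q.e.d.

Next we rewrite the hydra groups. Put $a=a_3$ and $q=ta_2^{-1}=a^{-1}ta$. Then $a_1=t^{-1}(qt^{-1}q^{-1})t^2$, and therefore
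$$\Gamma_2=\langle t,q\mid[t,q^{-1}tq]=1\rangle,\qquad\Gamma_3=\langle\Gamma_2,a\mid a^{-1}ta=q\rangle .$$
With $v=q^{-1}tq$, the group $\Gamma_2$ is the HNN extension of $\langle t,v\rangle\cong\mathbb Z^2$ with stable letter $q$.

**Lemma 7.2.** *There is an action of $\Gamma_2$ on $V$ in which $q$ acts as $\pi$, the group $\langle t\rangle$ has finitely many orbits, and the stabilizer $H$ of $x$ is finitely generated.*

**Proof:** Let $\ell>0$ be a common multiple of all moduli $m,m'$ in the description of $\pi$. Let $t$ act by $(i,n)\mapsto(i,n+\ell)$. If $\pi$ maps a class of modulus $m$ onto a class of modulus $m'$, then $t$ preserves both classes. On the second class $\pi^{-1}t\pi$ is the translation by $\ell m'/m$. So $t$ commutes with $\pi^{-1}t\pi$, and we have an action.

Since $\langle t\rangle$ has finitely many orbits, $H\backslash\Gamma_2/\langle t\rangle$ is finite. Thus $H$ acts on the Bass–Serre tree of $\Gamma_2$ with finite quotient. Its vertex stabilizers embed in $\mathbb Z^2$, so $H$ is finitely generated. q.e.d.

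**Proof of Theorem C:** The element $s=a^{-1}va$ commutes with $a^{-1}ta=q$. We claim that the resulting homomorphism
$$\Gamma'=\langle\Gamma_2,s\mid[s,q]=1\rangle\longrightarrow\Gamma_3$$
is injective. It is injective on $\Gamma_2$. Any other element has the form $g_0s^{k_1}g_1\cdots s^{k_m}g_m$ with $m\geq1$, all $k_i\ne0$, all $g_i\in\Gamma_2$, and $g_1,\dots,g_{m-1}\notin\langle q\rangle$. Its image is
$$g_0\,a^{-1}v^{k_1}a\,g_1\cdots a^{-1}v^{k_m}a\,g_m .$$
Since $v^{k_i}\notin\langle t\rangle$, this word is reduced, and it is nontrivial by Britton's lemma.

Let $L=\langle H,s\rangle$, a finitely generated subgroup of $\Gamma'$. We show that for $g\in\Gamma_2$,
$$gsg^{-1}\in L\iff xg\in O.\tag{4}$$
If $xg=xq^k$, then $g=hq^k$ with $h\in H$, and $gsg^{-1}=hsh^{-1}\in L$.

For the converse, let $\Gamma_2$ act on the first factor of $V\times\mathbb Z/2$. Let $s$ fix $(y,\delta)$ if $y\in O$, and send it to $(y,\delta+1)$ otherwise. This commutes with $q$, because $O$ is $q$-invariant. So $\Gamma'$ acts, and $L$ fixes $(x,0)$. If $xg\notin O$, then $gsg^{-1}$ moves $(x,0)$ to $(x,1)$. This proves (4).

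The orbit $x\Gamma_2$ contains $O$. It is a union of $\langle t\rangle$-orbits, hence a finite union of classes, and so it is recursive. For $y\in x\Gamma_2$ we can find $g$ with $xg=y$ by enumeration. By (4), an algorithm for membership in $L$ would therefore decide membership in $O$. So membership in $L\le\Gamma_3$ is undecidable.

By (1), membership in the associated right ideal is undecidable. Hence that ideal has no finite strong Gröbner basis for a decidable well-ordering. The same holds in $\Gamma_k\ge\Gamma_3$ for all $k\geq3$.

Finally, $\Gamma_1=\mathbb Z^2$, and Theorem A applies to the above splitting of $\Gamma_2$. Condition (T1) follows from the homomorphism to $\mathbb Z$ with $t\mapsto1$ and $q\mapsto0$. At each vertex only two different edge stabilizers occur, and they intersect trivially. This gives (T2). q.e.d.

**Remark 7.3.** A solvable subgroup problem does not suffice for being a Gröbner group. This follows from a tiling reduction of a standard kind. The metabelian group $G=\mathbb Z\wr\mathbb Z^2$ has solvable subgroup problem [Ro74].

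Let $x,y$ generate $\mathbb Z^2$, and let $R=K[z_m^{\pm1}\mid m\in\mathbb Z^2]$ be the group ring of the base. The quotient of $K[G]$ by the right ideal generated by $x-1$, $y-1$ and $f_1,\dots,f_l\in R$ is $R/\mathfrak a$, where $\mathfrak a$ is generated by all shifts of the $f_i$.

Given Wang tiles $1,\dots,k$, form the pairwise coprime polynomials $p_i=1+zp_1\cdots p_{i-1}$, and put $p=\prod p_i$ and $q_i=p/p_i$. As the $f_i$ take $p(z_0)$, and $q_i(z_0)q_j(z_e)$ for each pair $(i,j)$ of tiles that may not be adjacent in the direction $e$.

A zero of $\mathfrak a$ in an extension field gives a tiling: place tile $i$ at $m$ if $p_i(z_m)=0$. Conversely every tiling gives a zero. So $1\in\mathfrak a$ exactly when no tiling exists, and this is undecidable [Be66].

## 8 Concluding Remarks

The construction has three parts. Folding confines the interaction across an edge to a Noetherian module. The ordering of the tree filters this module with finitely many jumps, so that finitely many head modules determine the rest. Conditions (T1) and (T2) then bound the number of lifts. None of the orderings depends on $K$.

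The property is now decided for right-angled Artin groups and for hydra groups. It fails for one-relator groups in general, for free-by-cyclic groups in general, and for iterated cyclic splittings.

We have not characterized the Gröbner groups. We do not know whether (T1) and (T2) can be removed by using another ordering; without them we obtain only membership and syzygies. Limit groups in general and hyperbolic 3-manifold groups are not covered. We give no complexity bounds, and we do not treat two-sided ideals.
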